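\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{rem}[thm]{Remark}
\def\PP{{\mathbb P}}
\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}
\def\ZZ{{\mathbb Z}}
\def\O{{\mathcal O}}
\def\I{{\mathcal I}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\V{{\mathcal V}}
\def\eps{\varepsilon}
\def\Pic{\operatorname{Pic}}

\begin{document}

\title{Exceptional curves of large Clifford dimension and $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a converse to the construction of exceptional curves by Eisenbud, Lange, Martens and Schreyer. Let $C$ be a curve of large Clifford dimension $r$, with the genus and Clifford index that they conjectured, and satisfying an open general position condition. Then $C$ determines a possibly singular surface containing it, which is either a $K3$ surface with a line or a $K3$ surface blown up at a point. Both cases occur, and they give two irreducible components of dimension $4r+16$ of the locus of exceptional curves.
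\end{abstract}

\maketitle

\section{Introduction}

The gonality and the Clifford index of a smooth complex curve of genus at least $4$ differ by $2$ or $3$, by a theorem of Coppens and Martens \cite{cm}. The difference is $3$ precisely when the {\it Clifford dimension}, the least $r$ for which some $g^r_d$ computes the Clifford index, is at least $2$. Such curves are called {\it exceptional}.

For $r=2$ they are smooth plane curves. For every $r\geq 3$, Eisenbud, Lange, Martens and Schreyer \cite{elms} found examples in the linear system $|2H+\ell|$ on a $K3$ surface in $\PP^r$ containing a line $\ell$. These have genus $4r-2$ and Clifford index $2r-3$. It is conjectured in \cite{elms}, and proved there for $r\leq 9$, that every curve of Clifford dimension $r\geq3$ has these invariants. We denote by
\[ \E_r\subset{\mathcal M}_{4r-2} \]
the locus of curves of Clifford dimension $r$ and Clifford index $2r-3$. By \cite[Thms.~3.6 and 3.7]{elms}, a curve $C\in\E_r$ has gonality $2r$, and a unique line bundle $L$ computes its Clifford index. Moreover $2L\sim K_C$, and $L$ embeds $C$ in $\PP^r$ as an arithmetically Cohen--Macaulay curve with a one-dimensional family of $(2r-3)$-secant $(r-2)$-planes. We always consider $C$ in this embedding.

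Further examples have been looked for on one class of surfaces at a time: on del Pezzo and $K3$ surfaces by Knutsen \cite{kn1,kn2}, and on Enriques surfaces by Knutsen and Lopez \cite{kl}. In Clifford dimension at least $4$ these works found only curves in $|2H+\ell|$ on $K3$ surfaces. This raises the question whether being exceptional forces a curve to come from a $K3$ surface. To answer it one has to start from the curve alone and produce the surface. We do so for large $r$, under the condition
\begin{itemize}
\item[(P)] {\it the span of $r-2$ general points of $C$ lies on no quadric containing $C$.}
\end{itemize}
This condition is open in $\E_r$ and holds for the examples of \cite{elms}. It also holds as soon as one of the $(2r-3)$-secant $(r-2)$-planes meets $C$ in points in linearly general position.

\begin{thm}\label{thm:main}
There is an integer $r_0$ with the following property. Let $r\geq r_0$ and let $C\in\E_r$ satisfy {\rm (P)}. Then $C$ lies on a unique irreducible surface $X\subset\PP^r$ imposing at most $4r-1$ conditions on quadrics. The surface $X$ is arithmetically Cohen--Macaulay, its ideal is generated by quadrics, and it contains a line $\ell$ such that one of the following holds:
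\begin{itemize}
\item[(I)] $\deg X=2r-2$, $\omega_X\cong\O_X$ and $\I_{C/X}\cong\I_{\ell/X}(-2)$;
\item[(II)] $\deg X=2r-1$, $\I_{C/X}\cong\omega_X(-2)$, the line $\ell$ is trisecant to $C$, and $C\cup\ell$ is a quadric section of $X$.
\end{itemize}
\end{thm}

Suppose that $X$ is smooth. In case (I) it is a $K3$ surface and $C\sim 2H+\ell$. In case (II) we have $K_X\sim\ell$, so $X$ is the blow-up at one point of a $K3$ surface of degree $2r$, and $C$ is the normalization of a quadric section with a triple point there. In general $X$ is a singular version of one of these surfaces, and we make no claim about its singularities. Singular surfaces appear in the same way in the characterization of $K3$ curves by Arbarello, Bruno and Sernesi \cite{abs}.

The following consequence does not involve (P).

\begin{cor}\label{cor:main}
For $r\gg0$ the locus $\E_r$ has two distinct irreducible components of dimension $4r+16$. The examples of \cite{elms} are dense in the first. The general member of the second is the normalization of a quadric section with a triple point of a general $K3$ surface of degree $2r$ in $\PP^{r+1}$.
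\end{cor}

Theorem \ref{thm:main} stops short of a complete classification. We take the genus and the Clifford index as hypotheses, we do not know whether (P) can fail on $\E_r$, and the proof gives no value for $r_0$. Some restriction on $r$ is needed, since Corollary \ref{cor:main} is false for $6\leq r\leq9$ (Remark \ref{rem:small}).

Let us describe the proof. As in higher Castelnuovo theory \cite{ha2,pe,re}, we look for $X$ in an intersection of quadrics through $C$. The quadrics are too few for the known results of that theory to apply, and in case (II) one of them has to be discarded. Condition (P) lets us write them in the form used by Petri for canonical curves (see \cite[III.3]{acgh}, \cite{sc}), except that the coefficients are now vectors in a plane instead of scalars. We also borrow Petri's syzygies, and the use of symmetry among general points from Petrakiev \cite{pe}. The main point is a quadratic identity among the coefficients, which comes from the residue theorem. For large $r$ it singles out a tangent plane at each general point of $C$, and the syzygies show that these planes are tangent to a surface.

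Section \ref{sec:prel} contains the equations and the identity. In Section \ref{sec:proj} we show that the coefficients are sufficiently independent. The tangent planes are found in Section \ref{sec:tang} and the surface in Section \ref{sec:surf}. Surfaces of too small degree are excluded in Section \ref{sec:small}, and Theorem \ref{thm:main} is proved in Section \ref{sec:cases}. Corollary \ref{cor:main} is the subject of Section \ref{sec:fam}.

\section{Preliminary results}\label{sec:prel}

Let $C\in\E_r$ with $r\geq5$. Set $V=H^0(L)$, and let $I_n\subset S^nV$ be the space of forms of degree $n$ vanishing on $C$. We write
\[ N=r-2,\qquad [N]=\{1,\dots,N\}, \]
and by a {\it pair} we mean a subset of $[N]$ with two elements. Since $C$ imposes $4r-2$ conditions on quadrics, $\dim I_2=\binom N2$. Since $\deg L=4r-3$ is less than twice the gonality, $L$ is not a sum of two moving divisors. Hence
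\begin{equation}\label{eq:rank4}
\mbox{$C$ lies on no quadric of rank at most $4$.}
\end{equation}

\begin{lemma}\label{lem:open}
Condition {\rm (P)} is open in families. It holds if some $(r-2)$-plane contains $2r-3$ points of $C$ in linearly general position.
\end{lemma}

\begin{proof}
For $N$ independent points with span $\Lambda$, injectivity of $I_2\to H^0(\O_\Lambda(2))$ is an open condition on the curve and the points. Now take $N$ of the $2r-3$ given points. If a quadric contains $C$ and $\Lambda$ but not the $(r-2)$-plane, it cuts on the latter $\Lambda$ and a hyperplane through the remaining $r-1$ points, which is impossible. If it contains the $(r-2)$-plane, it contradicts \eqref{eq:rank4}.
\end{proof}

\begin{lemma}\label{lem:terr}
Let $Y\subset\PP^r$ be closed of dimension at most $2$ and let $3\leq j\leq r-2$. For general $p_1,\dots,p_j\in C$, every point of $Y\cap\langle p_1,\dots,p_j\rangle$ lies in the span of $j-1$ of the $p_k$.
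\end{lemma}

\begin{proof}
Otherwise we find, locally on $C^j$, a holomorphic map $y=\sum c_k(t)p_k(t_k)$ to the affine cone over $Y$, with all $c_k\neq0$. The vector $y$ and its partial derivatives span a space of dimension at most $3$, and $\partial y/\partial t_k\equiv c_kp_k'$ modulo $p_1,\dots,p_j$. So the $p_k$ and $p_k'$ span a space of dimension at most $j+2$. But $j$ general tangent lines of a nondegenerate curve span a vector space of dimension $\min\{2j,r+1\}\geq j+3$.
\end{proof}

From now on assume (P). Let $D=p_1+\dots+p_N$ be general, with span $\Lambda$. By the general position theorem $U=H^0(L-D)$ has dimension $3$ and generates $L-D$, so $U_k=H^0(L-D-p_k)$ has dimension $2$. Choose a general $x_k\in H^0(L-D+p_k)$ and use it to trivialize $L$ at $p_k$. Then $V=U\oplus\langle x_1,\dots,x_N\rangle$.

The choices $(p_k,x_k)_{k\in[N]}$ form an irreducible variety on which the symmetric group acts. Therefore the rank of a matrix built from a general choice does not change when the indices are permuted. We refer to this with the words {\it by symmetry}.

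\begin{lemma}\label{lem:petri}
\begin{itemize}
\item[(i)] The space $I_2$ has a basis indexed by the pairs, of the form
\[ f_{ij}=x_ix_j-\sum_{k}a^k_{ij}x_k-b_{ij},\qquad a^k_{ij}\in U,\quad b_{ij}\in S^2U. \]
If $k\neq i,j$, then $a^k_{ij}\in U_k$.
\item[(ii)] The quadrics in $I_2$ singular at $p_k$ are the sums $\sum_{e\not\ni k}c_ef_e$ with $\sum c_ea^k_e=0$.
\item[(iii)] We have $I_3\cap(S^2U\cdot V)=0$. For every $a\in U_k$ there is a unique $g_k(a)\in I_3$ congruent to $ax_k^2$ modulo $S^2U\cdot V$.
\end{itemize}
\end{lemma}

\begin{proof}
By (P), $I_2$ injects into the space of quadrics of $\Lambda$ through $D$. This space has the $x_ix_j$ as a basis, so the map is bijective. The differential of $f_{ij}$ at $p_k$ is $-a^k_{ij}$ if $k\neq i,j$, and it vanishes on the tangent line of $C$. The differential of $f_{kj}$ at $p_k$ is $x_j$ modulo $U$. This gives (i) and (ii).

By (P) the subspace $U\cdot V\subset S^2V$ maps isomorphically to $H^0(2L-D)$, as both have dimension $3r$. Let $M$ be the kernel of $U\otimes\O_C\to L-D$. Then $H^0(M\otimes L)=\bigwedge^2U$, and Serre duality gives $h^1(M(2L-D))=h^0(M\otimes L)=3$. Since $3L-2D$ is nonspecial, the map $H^1(M(2L-D))\to U\otimes H^1(2L-D)\cong U$ is surjective, hence injective. So $U\otimes H^0(2L-D)\to H^0(3L-2D)$ is surjective. It follows that $S^2U\cdot V\to H^0(3L-2D)$ is surjective, and both spaces have dimension $6r-2$. As $ax_k^2$ vanishes on $2D$, we get (iii).
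\end{proof}

For $u=\sum t_lx_l$ with $t_i=0$ we write $a^k_{iu}=\sum_l t_la^k_{il}$.

\begin{lemma}\label{lem:res}
There are nonzero alternating forms $[\ ,\ ]$ on the planes $U_k$ such that
\begin{equation}\label{eq:res}
[a^i_{ju},a^i_{ku}]+[a^j_{ku},a^j_{iu}]+[a^k_{iu},a^k_{ju}]=0
\end{equation}
for all distinct $i,j,k$ and all $u\in\langle x_l : l\neq i,j,k\rangle$.
\end{lemma}

\begin{proof}
Choose a basis $u_1,u_2,u_3$ of $U$ such that $u_1$ has a simple zero at every point of $D$. Taking determinants in this basis and identifying $2L$ with $K_C$, set
\[ [a,a']=\det(u_1,a,a')\operatorname{Res}_{p_k}(x_k^3/u_1),\qquad a,a'\in U_k. \]
It is enough to prove \eqref{eq:res} when $u(p_l)\neq0$ for all $l\neq i,j,k$. For $s=i,j,k$, Lemma \ref{lem:petri}(i) gives a relation $x_su=\sum_\nu v_{s\nu}u_\nu$ on $C$, where $v_{s\nu}\in V$ and $\sum_\nu v_{s\nu}(p_l)u_\nu=a^l_{su}$. Let $\Delta=\det(v_{s\nu})\in H^0(3L)$, and let $\Delta_\nu$ be obtained by replacing the $\nu$-th column with $(x_i,x_j,x_k)$. By Cramer's rule
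\[ \Delta/u=\Delta_1/u_1=\Delta_2/u_2=\Delta_3/u_3. \]
This is a rational differential whose only possible poles are simple poles at $p_i,p_j,p_k$. At $p_k$ we have $x_i=x_j=0$, so $\Delta_1(p_k)=\det(u_1,a^k_{iu},a^k_{ju})$, and similarly at the other two points. Thus \eqref{eq:res} is the residue theorem.
\end{proof}

\section{Inner projections}\label{sec:proj}

The purpose of this section is to prove that the vectors $a^k_{ij}$ satisfy no linear relation involving only a few indices $i,j$. This is the only step of the proof that is not effective.

\begin{prop}\label{prop:proj}
Fix $n_0\geq2$. Let $C\subset\PP^r$ be an irreducible nondegenerate curve lying on no quadric of rank at most $4$. If $r$ is large enough, depending only on $n_0$, then the projection of $C$ to $\PP^{n_0}$ from $r-n_0$ general points of $C$ lies on no quadric.
\end{prop}

\begin{proof}
Suppose that there is a sequence of counterexamples with $r\to\infty$. For each of them define curves $C_n\subset\PP^n$ by descending induction, starting from $C_r=C$. If $C_n$ is defined over a countable algebraically closed field $k_n\subset\CC$, choose $y_n\in C_n$ not defined over $k_n$. Let $C_{n-1}$ be the projection from $y_n$, defined over a field $k_{n-1}\supset k_n(y_n)$ of the same kind.

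Fix a nonprincipal ultrafilter on the sequence, and let $\KK_n\subset\KK$ be the ultraproducts of the fields $k_n\subset\CC$. They are algebraically closed of characteristic zero. The sequences of forms of fixed degree vanishing on the curves $C_n$ are the homogeneous elements of a prime ideal. It defines a variety $X_n\subset\PP^n_{\KK}$ over $\KK_n$. By construction $X_n$ is nondegenerate and lies on no quadric of rank at most $4$, the sequence $y_n$ is a generic point of $X_n$ over $\KK_n$, and $X_{n-1}$ is the projection of $X_n$ from it. By assumption $X_{n_0}\neq\PP^{n_0}$.

For $n>n_0$ the variety $X_n$ is therefore not linear, so its projection from a generic point has the same dimension. Hence $X_n$ has codimension at least $2$, and the projection is birational by the trisecant lemma. So there are constants $m,c$ with
\[ \dim X_n=m,\qquad \deg X_n=n+c\qquad(n\geq n_0). \]

Fix $n\gg0$. For every $j$, $X_n$ is the projection of $X_{n+j}$ from $j$ generic points, and the tangent spaces at these points project to $(m-1)$-planes in $X_n$. These are distinct. Indeed, if the first two coincided, the projection of $X_{n+j}$ from the first tangent space and the last $j-2$ points would have zero differential at the second point. But this point is generic and the image spans $\PP^{n-m+1}$. Thus $X_n$ contains infinitely many $(m-1)$-planes, and is swept out by an irreducible one-dimensional family of them. Let $\Gamma$ be the normalization of the parameter curve and $\PP(\V)\to X_n$ the universal family.

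This map is birational. This is clear if $m=1$. If $m\geq2$, two members through a general point meet in an $(m-2)$-plane. Were there two such members, a general member would meet infinitely many others, hence all, in dimension at least $m-2$. The members would then lie in one $m$-plane or contain one $(m-2)$-plane, and neither is possible.

So $\V$ is globally generated of rank $m$ and degree $n+c$, and $\Gamma$ is birational to a general curve section of $X_n$. This section spans $\PP^{n-m+1}$ and is nonspecial by Clifford's theorem. Hence $\Gamma$ has genus at most $c+m-1$ and carries a pencil $W\subset H^0(A)$ with $\deg A\leq c+m$. Let $V_n\subset H^0(\V)$ be the space of linear forms. Since $h^0(\V\otimes A)\leq n+c+m+m(c+m)$, the kernel of $W\otimes V_n\to H^0(\V\otimes A)$ has dimension at least $2$. This gives a $1$-generic $2\times2$ matrix of linear forms whose determinant vanishes on $X_n$, a contradiction.
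\end{proof}

From now until the end of Section \ref{sec:cases} we assume that $r$ is large. Let $E_k\subset U_k$ be the span of the $a^k_e$ with $e\not\ni k$.

\begin{cor}\label{cor:indep}
\begin{itemize}
\item[(i)] Let $J\subset[N]$ with $|J|\leq74$. If $\sum_{e\subset J}c_ea^k_e=0$ for all $k\notin J$, then all $c_e$ are zero.
\item[(ii)] We have $a^k_e\neq0$ whenever $k\notin e$. For any $j\neq k$, the space $E_k$ is spanned by the $a^k_{ij}$ with $i\neq j,k$.
\end{itemize}
\end{cor}

\begin{proof}
In (i), the quadric $\sum c_ef_e$ involves only $U$ and the $x_j$ with $j\in J$. So it contains the projection of $C$ from the points $p_k$ with $k\notin J$, and it is zero by Proposition \ref{prop:proj}. Taking $J=e$ and using symmetry we get $a^k_e\neq0$. If the $a^k_{ij}$ with $j$ fixed do not span $U_k$, then by symmetry $a^k_e$ and $a^k_{e'}$ are proportional whenever $e$ meets $e'$. They are then all proportional, and (ii) follows.
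\end{proof}

\section{The tangent planes}\label{sec:tang}

We now decide which quadrics through $C$ should define the surface. By symmetry
\[ \dim E_k=1+\eps,\qquad \eps\in\{0,1\}, \]
with $\eps$ independent of $k$. Let $I_2(p)\subset I_2$ be the space of quadrics singular at $p\in C$. By Lemma \ref{lem:petri}(ii) it has codimension $N+\eps$ for general $p$. Define
\[ I'=\sum_{p\ \mathrm{general}}I_2(p)\subset I_2. \]
This space does not depend on $D$.

\begin{prop}\label{prop:tang}
The space $I'$ has codimension $\eps$ in $I_2$. Consequently the scheme defined by $I'$ has a two-dimensional tangent space at a general point of $C$.
\end{prop}

\noindent{\it Proof.}
By Lemma \ref{lem:petri}(ii), a functional $\lambda\in I_2^*$ vanishes on $I_2(p_k)$ if and only if there is $\tau_k\in E_k^*$ with
\begin{equation}\label{eq:tau}
\lambda(f_e)=\tau_k(a^k_e)\quad\mbox{for all } e\not\ni k.
\end{equation}
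In particular $I_2(p_1)+I_2(p_2)$ has codimension at most $5$. Each further general point enlarges the sum until $I'$ is reached, so any seven of the $I_2(p_k)$ span $I'$.

By symmetry there are pairs $e_1,e_2\subset\{1,2,3,4\}$ such that $a^k_{e_1},a^k_{e_2}$ span $E_k$ for all $k\geq5$. For $k\geq5$ let $\Pi_k\subset\CC^6$ be the space of functions $e\mapsto\tau(a^k_e)$ on the pairs in $\{1,2,3,4\}$, where $\tau\in E_k^*$. Then $\Pi_k\cong E_k^*$, and the $\Pi_k$ span $\CC^6$ by Corollary \ref{cor:indep}(i). So $\dim\bigcap\Pi_k\leq\eps$. A functional vanishing on $I'$ gives an element of $\bigcap\Pi_k$, which determines the $\tau_k$ with $k\geq5$ and hence the functional. Therefore $I'$ has codimension at most $\eps$.

It remains to construct a nonzero $\lambda$ when $\eps=1$, that is when $E_k=U_k$. Let $J=\{1,\dots,74\}$. For a pair $\{i,j\}\subset J$, let $P_{ij}$ be the space of functions on $[N]\setminus J$ spanned by the coordinates of $k\mapsto a^i_{jk}\in U_i$ and of $k\mapsto a^j_{ik}\in U_j$. Thus $\dim P_{ij}\leq4$.

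\begin{claim}\label{cl:private}
The space $P_{12}$ is not contained in the sum of the other $P_e$ with $e\subset\{1,\dots,6\}$.
\end{claim}

\begin{proof}
Assume the contrary, and set $P=\sum_{e\subset J}P_e$. By symmetry, applied to the sets $\{i,j,1,2,3,4\}$, the space $P$ is spanned by the $P_e$ with $e$ meeting $\{1,2,3,4\}$. So $\dim P\leq16\cdot74=1184$.

For disjoint pairs $e,e'\subset J$ let $\omega(e,e')$ be the function $k\mapsto[a^k_e,a^k_{e'}]$ on $[N]\setminus J$. Take distinct $i,j,l,m\in J$ and polarize \eqref{eq:res} at $x_l,x_m$. The terms with upper index $i$ or $j$ are, as functions of $k$, elements of $P$. Hence
\[ \omega(il,jm)+\omega(im,jl)\in P. \]
Exchanging $(i,j)$ with $(l,m)$ gives $\omega(il,jm)-\omega(im,jl)\in P$. So every $\omega(e,e')$ lies in $P$. Now consider the linear map
\[ (c_e)_{e\subset\{5,\dots,74\}}\longmapsto\Big(\sum c_e\,\omega(e,e_1),\ \sum c_e\,\omega(e,e_2)\Big)\in P\oplus P. \]
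Since $a^k_{e_1},a^k_{e_2}$ is a basis of $U_k$, it is injective by Corollary \ref{cor:indep}(i). This gives $2415=\binom{70}2\leq2368$, a contradiction.
\end{proof}

\begin{claim}\label{cl:meet}
For $k\neq l$ there are nonzero $\tau_{kl}\in U_k^*$ and $\tau_{lk}\in U_l^*$ such that $\tau_{kl}(a^k_e)=\tau_{lk}(a^l_e)$ for all pairs $e$ avoiding $k$ and $l$.
\end{claim}

\begin{proof}
We may take $\{k,l\}=\{1,2\}$. By Claim \ref{cl:private} there is $u\in\langle x_m:m\notin J\rangle$ such that $(a^1_{2u},a^2_{1u})\neq0$, while $a^i_{ju}=0$ for all other pairs $\{i,j\}\subset\{1,\dots,6\}$. Let $3\leq c\leq6$ and $m\neq1,2,c$. Polarizing \eqref{eq:res} for the triple $1,2,c$ at $u,x_m$ gives
\begin{equation}\label{eq:meet}
[a^1_{2u},a^1_e]=[a^2_{1u},a^2_e]
\end{equation}
for $e=\{c,m\}$. The span of the vectors $(a^1_e,a^2_e)\in U_1\oplus U_2$, with $e\subset\{3,\dots,N\}$, is generated by four of them. By symmetry we can assume that each of the four pairs meets $\{3,4,5,6\}$. So \eqref{eq:meet} holds for all $e\subset\{3,\dots,N\}$. For these $e$ the $a^1_e$ span $U_1$ and the $a^2_e$ span $U_2$, so $a^1_{2u}$ and $a^2_{1u}$ are both nonzero.
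\end{proof}

\noindent{\it Conclusion of the proof of Proposition \ref{prop:tang}.}
By Claim \ref{cl:meet} the lines $\PP(\Pi_k)\subset\PP^5$ meet pairwise. They span $\PP^5$, so by symmetry they are distinct, and they all pass through one point. Choose $\tau_k\in U_k^*$, for $k\geq5$, representing one and the same nonzero vector of $\bigcap\Pi_k$. Then $(\tau_{kl},\tau_{lk})$ is a multiple of $(\tau_k,\tau_l)$. Hence $\tau_k(a^k_e)$ does not depend on the index $k\geq5$ outside $e$, and \eqref{eq:tau} defines a nonzero functional. It vanishes on $I_2(p_k)$ for all $k\geq5$, and so on $I'$. \qed

\section{The surface}\label{sec:surf}

Let $Y\subset\PP^r$ be the scheme defined by $I'$. We show that $Y$ is a surface and bound its Hilbert function.

If $\eps=1$, let $I'=\ker\lambda$ and fix $Q\in I_2$ with $\lambda(Q)=1$. If $\eps=0$, set $\lambda=0$ and $Q=0$. In both cases put $\lambda_{ij}=\lambda(f_{ij})$, so that $I'$ is spanned by the quadrics $f'_{ij}=f_{ij}-\lambda_{ij}Q$. Let $\tau_k\in E_k^*$ be given by \eqref{eq:tau}, and let $\alpha_k$ span its kernel, which is one-dimensional.

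For distinct $i,j,k$ we have the analogue of Petri's syzygy
\[ g_j(a^j_{ik})-g_k(a^k_{ij})=x_kf_{ij}-x_jf_{ik}+\sum_{l\neq k}a^l_{ij}f_{lk}-\sum_{l\neq j}a^l_{ik}f_{lj}, \]
because both sides lie in $I_3$ and agree modulo $S^2U\cdot V$. Set $h_k(a)=g_k(a)+\tau_k(a)x_kQ$ for $a\in E_k$. Substituting $f_e=f'_e+\lambda_eQ$ we obtain
\begin{equation}\label{eq:syz}
h_j(a^j_{ik})-h_k(a^k_{ij})-u_{ijk}Q=x_kf'_{ij}-x_jf'_{ik}+\sum_{l\neq k}a^l_{ij}f'_{lk}-\sum_{l\neq j}a^l_{ik}f'_{lj},
\end{equation}
where $u_{ijk}=\sum_{l\neq k}\lambda_{lk}a^l_{ij}-\sum_{l\neq j}\lambda_{lj}a^l_{ik}\in U$.

For a nonempty $J\subset[N]$, consider the external direct sum $\F_J=U\oplus\bigoplus_{k\in J}E_k$ and its elements
\[ \rho_{ijk}=(-u_{ijk},\,a^j_{ik},\,-a^k_{ij})\in U\oplus E_j\oplus E_k, \]
where $j,k\in J$ and $i\in[N]$ are distinct. Let $\G_J$ be the quotient of $\F_J$ by these elements, and set $\G=\G_{[N]}$. Define $h:\F_{[N]}\to S^3V$ as multiplication by $Q$ on $U$ and as $h_k$ on $E_k$. Then $h(\rho_{ijk})$ is the cubic \eqref{eq:syz}.

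\begin{lemma}\label{lem:stab}
The map $\G_J\to\G_{J'}$ is surjective for $J\subset J'$, and $\G_J\to\G$ is bijective if $|J|\geq11$.
\end{lemma}

\begin{proof}
Surjectivity follows from Corollary \ref{cor:indep}(ii). In particular there is a retraction $\sigma:\F_{[N]}\to\F_{\{1\}}$ such that $a=\sigma(a)$ in $\G_{\{1,k\}}$ for all $a\in E_k$. The kernel of $\F_{\{1\}}\to\G$ is spanned by the $\sigma(\rho_{ijk})$, hence by five of them. Since $\sigma(\rho_{ijk})$ vanishes in $\G_{\{1,j,k\}}$, we have $\G_J\cong\G$ for some $J$ with $|J|\leq11$. By symmetry $\dim\G_J$ depends only on $|J|$.
\end{proof}

\begin{prop}\label{prop:smooth}
At a general point of $C$, the scheme $Y$ is a smooth surface.
\end{prop}

\begin{proof}
We work at $p_1$. Set $V_1=H^0(L-p_1)$ and $J=[N]\setminus\{1\}$. Let $q=\sum_{1<i<j}c_{ij}f_{ij}\in I_2(p_1)$ and put $\varphi=\sum c_{ij}\rho_{ij1}$. By Lemma \ref{lem:petri}(ii) we have $\varphi\in\F_J$. It vanishes in $\G$, hence in $\G_J$ by Lemma \ref{lem:stab}. So it is a combination of elements $\rho_{ijk}$ with $j,k\neq1$, and \eqref{eq:syz} gives $h(\varphi)\in V_1\cdot I'$. On the other hand \eqref{eq:syz} and $\lambda(q)=0$ give $h(\varphi)\equiv x_1q$ modulo $V_1\cdot I'$. Therefore
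\[ x_1I_2(p_1)\subset V_1\cdot I'. \]
By Proposition \ref{prop:tang} and Nakayama's lemma, the ideal of $Y$ at $p_1$ is generated by $r-2$ quadrics with independent differentials.
\end{proof}

\begin{lemma}\label{lem:dim}
We have $\dim Y=2$, and the only points of $Y\cap\Lambda$ are $p_1,\dots,p_N$.
\end{lemma}

\begin{proof}
The scheme $Y\cap\Lambda$ is defined by the equations $x_ix_j=\lambda_{ij}Q$. If $\eps=0$ it equals $D$. If $\eps=1$, all $\lambda_{ij}$ are nonzero by symmetry. Away from $D$ we then have $Q\neq0$, all $x_i\neq0$ and $\lambda_{jk}x_i=\lambda_{ik}x_j$. So there is at most one further point, it is reduced, and all its coordinates are nonzero.

A component of $Y$ of dimension at least $3$ misses $D$ by Proposition \ref{prop:smooth}. It therefore meets $\Lambda$ in one reduced point, so it is a $3$-plane and $\eps=1$. In the space of quadrics containing this $3$-plane, $I'$ has codimension $(4r-1)-10=4r-11$. The quadrics $w_1v_1+w_2v_2$, with $w_1,w_2$ vanishing on the $3$-plane, form a cone of dimension $2(r-5)+2r+1=4r-9$. This contradicts \eqref{eq:rank4}. Hence $\dim Y=2$, and Lemma \ref{lem:terr} excludes the further point.
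\end{proof}

\begin{lemma}\label{lem:span}
For every $k$, the space $\G$ is spanned by $U$ and $\alpha_k$.
\end{lemma}

\begin{proof}
Let $\overline\G$ be the quotient of $\G$ by the image of $U$. Each $E_k$ surjects onto it, so we may assume $\eps=1$. If the statement fails, then by symmetry every $\tau_k$ descends to a functional on $\overline\G$. The class $F_{ijk}\in\overline\G$ of $a^k_{ij}$ is symmetric in $i,j,k$, and $\tau_k(F_{ijk})=\lambda_{ij}$. By symmetry the $\tau_k$ are either pairwise independent or all proportional.

In the first case $E_k\cong\overline\G$. If $\xi_{ij},\xi_{ji}$ is the basis dual to $\tau_i,\tau_j$, then $F_{ijk}=\lambda_{jk}\xi_{ij}+\lambda_{ik}\xi_{ji}$. So the $15$ functions $k\mapsto F_{ijk}$, with $i,j\leq6<k$, lie in a space of dimension at most $12$. This contradicts Corollary \ref{cor:indep}(i).

In the second case there are $c_k\neq0$ such that $c_k\lambda_{ij}$ is symmetric in $i,j,k$. Then $\lambda_{ij}/c_ic_j$ is constant. So $\lambda$ is a multiple of evaluation at the point of $\Lambda$ with coordinates $x_k=c_k$. This point lies on $Y$, against Lemma \ref{lem:dim}.
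\end{proof}

\begin{prop}\label{prop:hilb}
Let $\overline R$ be the quotient of $\operatorname{Sym}V$ by $I'$ and two very general linear forms. Then $\dim\overline R_2\leq2N+1+\eps$, and $\dim\overline R_n\leq2N+2+\eps$ for $n\geq3$.
\end{prop}

\begin{proof}
By semicontinuity we may take the two forms general in $U$. Then $\overline R$ is generated by the $x_k$ and one element $u\in U$, and each $\alpha_k$ becomes a nonzero multiple of $u$. In $\overline R$ set
\[ B_2=\langle u^2,ux_1,\dots,ux_N,Q\rangle,\qquad B_3=uB_2+\langle ux_k^2\rangle,\qquad B_n=u^{n-3}B_3. \]
We have $x_ix_j\in B_2$ for $i\neq j$. By \eqref{eq:syz}, $h$ induces a map $\G\to\overline R_3$, and by Lemma \ref{lem:span} we have $B_3=uB_2+h(\G)$. Hence $B_3$ does not depend on $k$, and it contains every $x_jQ$. It follows that $x_jB_2\subset B_3$. For $k\neq j$ we have $x_j\cdot ux_k^2\in ux_kB_2$, so $x_jB_3\subset B_4$.

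Thus $\bigoplus B_n$ is an ideal containing all quadratic monomials except possibly the $x_k^2$. Therefore $\overline R_n=B_n+\langle x_1^n,\dots,x_N^n\rangle$ for $n\geq2$, and the bounds follow.
\end{proof}

\section{Surfaces of degree at most $2r-3$}\label{sec:small}

A lower bound for the degree of the surface will come from the next statement, whose proof is a case analysis of ruled surfaces.

\begin{prop}\label{prop:small}
Let $H$ be a base-point free divisor on a smooth projective surface $\Sigma$, defining a birational morphism, with $h^0(H)\geq r+1$ and $H^2\leq2r-3$. If $r$ is large enough, then $H$ is linearly equivalent to a sum of two moving divisors.
\end{prop}

\begin{proof}
Set $\delta=H^2$ and $\kappa=-K_\Sigma.H$, and let $\gamma$ be the genus of a general member of $|H|$. On this curve $H$ is nonspecial by Clifford's theorem. So
\[ \gamma\leq\delta+1-r\leq r-2,\qquad \kappa=\delta-2\gamma+2\geq2r-\delta\geq3, \]
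and $\Sigma$ is birationally ruled. We are free to blow up points and to contract $(-1)$-curves orthogonal to $H$.

{\bf Case 1: $\Sigma$ is rational.} We may assume that $\Sigma$ is obtained from $\PP^2$ by at least three blow-ups. Every Cremona transform $e_0,e_1,\dots$ of the standard basis of $\Pic\Sigma$ satisfies $h^0(e_i)\geq1$ and $h^0(e_0-e_1)\geq2$, by semicontinuity from the case of general points \cite{na}. Choose one with $d=H.e_0$ minimal and write $H=de_0-\sum m_ie_i$ with $m_1\geq m_2\geq\dots\geq0$. Then $d\geq m_1+m_2+m_3$. Put
\[ m=m_3,\quad x=m_1-m,\quad y=m_2-m,\quad z=d-m_1-m_2-m_3. \]
Expanding $\delta-m\kappa=d(d-3m)-\sum m_i(m_i-m)$ and using $x\geq y$, we get
\[ \delta\geq m(\kappa+2x+2y+3z)+(y+z)^2+\sum_{i\geq3}m_i(m-m_i). \]
We claim that $5m\leq\delta+8$. This is clear unless $x=y=z=0$, $\kappa\leq4$ and $m\geq6$. In that case $\sum m_i=9m-\kappa$, so either two of the $m_i$ lie strictly between $0$ and $m$, or one equals $m-\kappa$. The last sum is then at least $2m-8$, which proves the claim.

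Now $F=e_0-e_1$ satisfies $H.F=2m+y+z\leq\frac25(\delta+8)+\sqrt\delta\leq r-2$. Hence $h^2(H-F)=0$ and
\[ h^0(H-F)\geq\chi(H)-H.F-1\geq2, \]
since $\chi(H)=1+\frac12(\delta+\kappa)\geq r+1$.

{\bf Case 2: $\Sigma$ is ruled over a curve $\Gamma$ of genus $q\geq1$.} We may assume that no $(-1)$-curve is orthogonal to $H$. Let $F$ be a general fibre and $a=H.F$. We reach a geometrically ruled surface by successively contracting $(-1)$-curves of degrees $m_i$ with $1\leq m_i\leq a/2$. On that surface $(aK+2H)^2=0$, whence
\begin{equation}\label{eq:ruled}
\delta=a\kappa+(2q-2)a^2+\sum m_i(a-m_i).
\end{equation}
Let $A$ be a pencil on $\Gamma$ of degree $k\leq(q+3)/2$. Since $k$ fibres impose at most $k(a+1)$ conditions on $|H|$, we are done unless $k(a+1)\geq r$, which we now assume.

If $q\geq2$ and $a\geq2$, then \eqref{eq:ruled} gives $(q-1)a^2\leq r$. Hence $k(a+1)\leq\frac38r+2\sqrt r+2<r$, a contradiction.

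If $q=1$, then $a\geq(r-2)/2$ and $\delta\leq4a+1$. By \eqref{eq:ruled} we have $\kappa\leq4$ and $K_\Sigma^2\geq-1$. Riemann--Roch gives $h^0(F-K_\Sigma)\geq3+K_\Sigma^2\geq2$. Also $h^0(K_\Sigma+H)\geq\gamma-1$, so $h^0(K_\Sigma+H-F)\geq\gamma-a\geq a/2-1\geq2$. This is the required decomposition.

If $a=1$, then $r-3\leq q=\gamma\leq r-2$ and $\Sigma=\PP(\V)$, with $\V$ globally generated of degree $\delta$ and $h^0(\V)\geq r+1>\delta/2+2$. By Clifford's theorem for semistable bundles \cite{bgn}, $\V$ has a destabilizing line subbundle $M$. Let $d\geq0$ be the degree of $\V/M$. Then $h^0(\V/M)\leq d/2+1$, so $M$ is nonspecial and
\[ \delta-d+1-q=h^0(M)\geq r-d/2. \]
It follows that $d\leq2$ and $h^0(M-A)\geq r-1-k\geq2$.
\end{proof}

\section{The two cases}\label{sec:cases}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:smooth} there is a unique component $X$ of $Y$ containing $C$, and it is a surface smooth at the general point of $C$. We first show that
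\begin{equation}\label{eq:deg}
\deg X\geq2r-2+\eps=2N+2+\eps.
\end{equation}
If $\eps=1$, the quadrics of $I_2$ cut out only $C$ near a general point of $C$. So $Q$ does not vanish on $X$, and $2\deg X\geq4r-3$. If $\eps=0$ and $\deg X\leq2r-3$, apply Proposition \ref{prop:small} to a resolution of $X$. No member of $|H|$ contains $C$, as $H.C>H^2$. So $L$ is a sum of two moving divisors, a contradiction.

Let $R=\operatorname{Sym}V/(I')$, and let $Z\subset\PP^N$ be a very general linear section of $X$ of codimension $2$. The ring $\overline R$ of Proposition \ref{prop:hilb} surjects onto the coordinate ring of $Z$, so equality holds in \eqref{eq:deg}. Being in linearly general position, $Z$ imposes independent conditions on cubics and at least $2N+1$ conditions on quadrics. If $\eps=1$ it imposes $2N+2$ conditions on quadrics. Otherwise, by Castelnuovo's lemma \cite[III.2]{acgh}, all quadrics through $Z$ would contain a rational normal curve, against Proposition \ref{prop:hilb}.

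Therefore $\overline R$ is the coordinate ring of $Z$, and the quotient of $R$ by three general linear forms has length $\deg X$. The ring $R$ has dimension $3$ and multiplicity at least $\deg X$. So it is Cohen--Macaulay of multiplicity $\deg X$, and is thus the coordinate ring of $X$. Its Hilbert series is
\[ \big(1+Nt+(N+\eps)t^2+t^3\big)/(1-t)^3. \]

Let ${\mathfrak J}\subset R$ be the ideal of $C$. The ring $R_C=R/{\mathfrak J}$ is Cohen--Macaulay, with canonical module $R_C(2)$ and $h$-vector $(1,N+1,2N+1,N+1,1)$. Hence ${\mathfrak J}$ has depth $3$, and the Hilbert series of ${\mathfrak J}(2)$ and of the canonical module $\omega_R$ are respectively
\[ \frac{\eps+(N+1)t+Nt^2+t^3}{(1-t)^3}\quad\mbox{and}\quad\frac{1+(N+\eps)t+Nt^2+t^3}{(1-t)^3}. \]
The exact sequence
\[ 0\to\omega_R\to\operatorname{Hom}({\mathfrak J},\omega_R)\to R_C(2)\to0 \]
provides a nonzero map ${\mathfrak J}(2)\to\omega_R$ of degree zero. It is injective because $R$ is a domain. We will use that a graded Cohen--Macaulay module of dimension $2$ and multiplicity $1$ is a twist of the coordinate ring of a line.

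{\bf Case (I): $\eps=0$.} An element of degree $0$ of $\omega_R$ gives an injection $R\to\omega_R$, which is bijective by the Hilbert series. The cokernel of ${\mathfrak J}(2)\to\omega_R\cong R$ has depth at least $2$ and Hilbert series $1/(1-t)^2$. So ${\mathfrak J}(2)$ is isomorphic to the ideal of a line $\ell\subset X$.

{\bf Case (II): $\eps=1$.} Now ${\mathfrak J}(2)\cong\omega_R$. The module ${\mathfrak J}/RQ$ has depth at least $2$ and Hilbert series $t^3/(1-t)^2$. So the ideal sheaf of $C$ in $X\cap\{Q=0\}$ is $\O_\ell(-3)$ for a line $\ell$. This means that $X\cap\{Q=0\}=C\cup\ell$ and that $C\cap\ell$ has length $3$.

Finally, let $X'\supset C$ be an irreducible surface whose quadrics form a subspace $I''\subset I_2$ of codimension at most $1$. Their differentials have rank at most $N$ at a general point $p\in C$. If this rank equals the rank $N+\eps$ for $I_2$, then $\eps=0$. In that case $N$ quadrics of $I''$ define a smooth surface near $p$ containing both $X$ and $X'$. If the rank is smaller, then $I''\supset I_2(p)$ for general $p$, so $I''\supset I'$ and $X'\subset Y$. Either way $X'=X$.
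\end{proof}

\section{Two components of $\E_r$}\label{sec:fam}

It remains to see that both cases of Theorem \ref{thm:main} occur.

\begin{prop}\label{prop:I}
Let $X\subset\PP^r$, $r\geq5$, be a smooth $K3$ surface of degree $2r-2$ containing a line $\ell$. Every $C\in|2H+\ell|$ that belongs to $\E_r$ satisfies {\rm (P)}.
\end{prop}

\begin{proof}
Since $2H-C$ is not effective, $C$ and $X$ lie on the same quadrics. A general secant line of $C$ meets $X$ in no third point, for otherwise these quadrics would contain all secant lines of $C$. By Lemma \ref{lem:terr} the only points of $X\cap\Lambda$ are therefore the $p_k$. The intersection is reduced, since the tangent plane at $p_k$ misses the span of the other $r-3$ general points.

So a general hyperplane through $\Lambda$ cuts $X$ in a smooth canonical curve $\Gamma$ of genus $r$, on which $|K_\Gamma-D|$ is a base-point free pencil. The kernel of $H^0(K_\Gamma-D)\otimes H^0(K_\Gamma)\to H^0(2K_\Gamma-D)$ is $H^0(\O_\Gamma(D))=\CC$, which is the trivial relation. Hence a quadric containing $X$ and $\Lambda$ contains the hyperplane, and is zero.
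\end{proof}

We will use the following criterion of Knutsen \cite[Prop.~4.1]{kn2}. Let $H$ and $\ell$ be smooth curves on a $K3$ surface, with $H^2=2r-2\geq2$, $\ell^2=-2$ and $H.\ell=1$. Suppose that no divisor $B$ satisfies
\begin{equation}\label{eq:kn}
0\leq B^2\leq2r-3\quad\mbox{and}\quad0<B.(2H+\ell-B)\leq2r-2.
\end{equation}
Then $|2H+\ell|$ is base-point free and its smooth members belong to $\E_r$, with $L=\O_C(H)$.

\begin{prop}\label{prop:II}
Let $r\gg0$ and let $x$ be a general point of a general $K3$ surface of degree $2r$ in $\PP^{r+1}$. The normalization of a general quadric section with a triple point at $x$ belongs to $\E_r$, satisfies {\rm (P)}, and is as in case {\rm (II)} with $X$ smooth.
\end{prop}

\begin{proof}
We degenerate to a curve of Proposition \ref{prop:I}. There is a $K3$ surface $\Sigma$ with Picard lattice $\ZZ\hat H\oplus A_2(-1)$, where $\hat H$ is nef and $\hat H^2=2r$ \cite{mo}. The second summand is generated by smooth rational curves $\ell_1,\ell_2$ with $\ell_1.\ell_2=1$. Put $H=\hat H-\ell_1-\ell_2$. Then $H^2=2r-2$ and $H.\ell_i=1$. Any other irreducible curve has class $a\hat H+\beta$ with $a\geq1$ and $-\beta^2\leq2ra^2+2$, so its degree with respect to $H$ is at least $2r-2\sqrt{r+1}$. By \cite{sd}, $H$ is very ample, and $\hat H$ maps $\Sigma$ onto a projectively normal surface $\hat X\subset\PP^{r+1}$ with one singular point $x$, of type $A_2$.

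Write $2H+\ell_1=2\hat H-\zeta$, where $\zeta=\ell_1+2\ell_2$ and $\zeta^2=-6$. Suppose that $B=a\hat H+\beta$ satisfies \eqref{eq:kn}. Then $a\geq1$ and $a(4r-\sqrt{12r})\leq B.(2\hat H-\zeta)\leq4r-5$, so $a=1$. But then
\[ B.(2\hat H-\zeta-B)=2r+\zeta^2/4-(\beta+\zeta/2)^2>2r-2, \]
a contradiction. So a general $C\in|2H+\ell_1|$ lies in $\E_r$, and it satisfies (P) by Proposition \ref{prop:I}.

The curve $C$ misses $\ell_1$ and meets $\ell_2$ in three distinct points. Its image $\hat C$ is a quadric section of $\hat X$, because $C+\zeta\sim2\hat H$. Near $x$ write $\hat X=\{uv=w^3\}$, where $u,v,w$ vanish along $(\ell_1,\ell_2)$ to orders $(1,2),(2,1),(1,1)$. The equation of the quadric vanishes to orders $(1,2)$, so its linear part is a nonzero multiple of $u$. Thus $\hat C$ has a planar triple point at $x$. This point is ordinary, since it has three branches and lowers the genus by $3$.

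Consider the triples near $(\hat X,x,\hat C)$ formed by a surface, a point on it and a quadric section. Modulo projectivities they depend on $19+2+(4r+1)$ parameters. Near the point, the surface is a hypersurface in a smooth threefold, in which the quadric cuts a smooth surface. Having a triple point at the marked point is therefore given by six equations. So such triples depend on at least $4r+16$ parameters.

Suppose that in such a triple the surface is singular at the marked point. Its tangent cone then contains the tangent plane of the quadric. So the singularity is again of type $A_2$, and the quadric satisfies three linear conditions. These triples depend on at most $17+(4r-2)=4r+15$ parameters. Hence $(\hat X,x,\hat C)$ is a limit of triples in which the surface is smooth at the triple point. The latter form an irreducible family, namely a $\PP^{4r-5}$-bundle over the space of pointed surfaces.

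Near $\hat C$ the curves of this family can be normalized simultaneously. Projection from the triple point gives a $g^r_{4r-3}$ on each normalization, which specializes to $|L|$. Among curves with a $g^r_{4r-3}$, membership in $\E_r$ is an open condition, and so is (P) by Lemma \ref{lem:open}. Finally, the projection of a general $K3$ surface from $x$ is smooth of degree $2r-1$ and imposes at most $4r-1$ conditions on quadrics. It is therefore the surface $X$ of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Both constructions have irreducible parameter spaces (see \cite{do} for the first). Their dimensions are $18+(4r-2)$ and $19+2+(4r-5)$, both equal to $4r+16$. A general curve of either family determines $L$ and $X$. So the images in $\E_r$ have dimension $4r+16$ and distinct closures.

Let $C_0$ be very general in one of the two families, and let $C_t$ be a small deformation of it in $\E_r$. Since $L$ is unique, after a base change this is a family of curves in $\PP^r$. By Lemma \ref{lem:open}, Theorem \ref{thm:main} applies to $C_t$. We claim that $C_t$ and $C_0$ fall in the same case. In case (II) this holds because the differentials of $I_2$ have the maximal rank $r-1$. In case (I), every line trisecant to $C_0$ lies on $X_0$, while $\Pic X_0=\ZZ H\oplus\ZZ\ell$ shows that all intersection numbers with $C_0$ are divisible by $4r-3$. So $C_0$ has no trisecant line, and neither has $C_t$.

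It follows that the spaces $I_2(p)$ and $I'$ vary continuously with $t$. The flat limit of $X_t$ is then contained in $X_0$ and has the same Hilbert polynomial, so it equals $X_0$. Hence $X_t$ is a smooth deformation of $X_0$ carrying the classes $H$ and $C_t$. Therefore $C_t$ lies in the closure of the family of $C_0$.
\end{proof}

\begin{rem}\label{rem:small}
{\rm The locus $\E_r$ is open in the locus of curves having a theta-characteristic with $r+1$ sections. By \cite{ha1}, each of its components thus has dimension at least
\[ 3(4r-2)-3-\binom{r+1}2=4r+16+\frac{(r-5)(10-r)}2. \]
For $6\leq r\leq9$ this exceeds $4r+16$. So for these values the general member of a component of $\E_r$ arises from neither of the two constructions.}
\end{rem}

\end{document}
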